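# A sharp two-term lower bound for the averaged heat trace on closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed surface with Euler characteristic $\chi$, carrying an arbitrary metric of area $V$. Write the trace of the heat operator as $V/4\pi t+\chi/6+R(t)$. We prove that
$$\int_0^T \frac{t^{3/2}R(t)}{\sqrt{T-t}}\,dt>0$$
for every $T>0$. Thus the two-term small time expansion of the heat trace becomes a lower bound at all times after half an integration. No curvature hypothesis is made, neither constant can be increased, and any potential of mean zero may be added to the Laplacian. On the sphere this is an averaged two-term form of the conjecture that the round metric minimizes the heat trace. We deduce lower bounds with the exact Weyl constant for $\operatorname{trace}(\Delta+\mu)^{-s}$ when $1<s\le 5/2$, and bounds at every cutoff for the regularized trace of $\Delta^{-1}$ and for $\det\Delta$. The proof rests on a sharp inequality between the entropy of the heat kernel and its values on the diagonal, which holds on every closed Riemannian manifold. The method also applies to Kähler metrics in all dimensions.

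## Section 1. Introduction and Results.

Let $(M,g)$ be a closed, connected surface with area element $dV$, area $V$ and Euler characteristic $\chi$. Denote the eigenvalues of the Laplace-Beltrami operator $\Delta$ by $0=\lambda_0<\lambda_1\le\dots$. The Robin mass $m(x)$ is the limit of $G(x,y)+\frac1{2\pi}\log d(x,y)$ as $y\to x$, where $G$ is the Green's function, and $\operatorname{trace}\Delta^{-1}=\int_M m\,dV$. Morpurgo [Mor1] showed that the inequality of Carlen-Loss [CL] and Beckner [Be] has the following meaning.

**Spectral form of the logarithmic Hardy-Littlewood-Sobolev inequality.** *Among the metrics on $S^2$ of a given area, the round ones minimize $\operatorname{trace}\Delta^{-1}$.*

Okikiolu [Ok1], [Ok2] studied the corresponding minimization problem on other manifolds. The round metrics also maximize $\det\Delta$, see [On], [OPS], and they maximize $\lambda_1$, see [H].

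All three statements concern the heat trace $Z(t)=\sum_j e^{-t\lambda_j}$. Define $R(t)$ by
$$
Z(t)=\frac V{4\pi t}+\frac\chi6+R(t). \tag{1.1}
$$
Then $R(t)=O(t)$ as $t\to0$, see [MS]. Write $\gamma$ for Euler's constant and $E_1(z)=\int_z^\infty e^{-u}\,du/u$. For every $T>0$ we have the standard identities
$$
\operatorname{trace}\Delta^{-1}=\int_0^T R\,dt+\sum_{j\ge1}\frac{e^{-T\lambda_j}}{\lambda_j}+\frac V{4\pi}(\log 4T-\gamma)+\Big(\frac\chi6-1\Big)T, \tag{1.2}
$$
$$
-\log\det\Delta=\int_0^T R\,\frac{dt}t+\sum_{j\ge1}E_1(T\lambda_j)-\frac V{4\pi T}+\Big(\frac\chi6-1\Big)(\log T+\gamma). \tag{1.3}
$$
Their derivation is recalled in Section 3.

Let $Z_0$ be the heat trace of the round sphere of area $V$. Letting $T\to\infty$, we see that the logarithmic HLS inequality and Onofri's inequality say that $Z-Z_0$ has non-negative integral against $dt$ and $dt/t$ respectively. Hersch's inequality gives the sign of $Z-Z_0$ for large $t$. All three would follow from one statement.

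**Heat trace conjecture.** *For every metric on $S^2$ and every $t>0$, we have $Z(t)\ge Z_0(t)$.*

The question goes back to Morpurgo [Mor2], who proved a local version near the round metric. Fischetti, Wallis and Wiseman [FWW] formulate the conjecture also for $\Delta+cK$, where $K$ is the Gaussian curvature and $c$ is a constant, and give perturbative and numerical evidence.

Already the leading term is a difficulty, because the estimate $R(t)=O(t)$ is not uniform in the metric. Comparison theorems such as [ChY] need a lower bound on the curvature, and Kröger's inequality [Kr] needs the Euclidean Fourier transform. Without such hypotheses, the bounds I know of come from estimates of individual eigenvalues [Ko]. The optimal estimate on the sphere is $\lambda_jV\le8\pi j$, due to Karpukhin, Nadirashvili, Penskoi and Polterovich [KNPP]. It gives $Z(t)>V/8\pi t$, which is half of the Weyl term. Since their estimate is sharp for each $j$, the missing factor cannot be recovered one eigenvalue at a time.

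In this paper we obtain both terms of (1.1) with their exact constants, on every surface, after an average in time.

**Theorem 1.** *Let $M$ be a closed, connected surface, orientable or not, with any smooth metric. Then for every $T>0$,*
$$
\int_0^T\Big(Z(t)-\frac V{4\pi t}-\frac\chi6\Big)\frac{t^{3/2}}{\sqrt{T-t}}\,dt\ >\ 0. \tag{1.4}
$$
*The same inequality holds for $Z(t)=\operatorname{trace}e^{-t(\Delta+U)}$, where $U$ is any smooth real function with $\int_MU\,dV=0$.*

**Remarks.** 1. Both constants are optimal for each individual metric. Since $R(t)=O(t)$, increasing either $V/4\pi$ or $\chi/6$ makes (1.4) false for small $T$.

2. We do not prove the heat trace conjecture itself. Theorem 1 falls short of it in two respects. It involves an integration of order $1/2$, and it compares $Z$ with the first two terms of $Z_0$ rather than with $Z_0$. To measure the second defect, introduce the probability measure
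$$
d\beta_T(t)=\frac2{\pi T}\sqrt{\frac t{T-t}}\ dt,\qquad 0<t<T.
$$
On a sphere of area $4\pi$ we have $tZ_0(t)=1+t/3+t^2/15+O(t^3)$. So Theorem 1 gives
$$
\int tZ(t)\,d\beta_T\ >\ \Big(1-\frac{T^2}{24}+O(T^3)\Big)\int tZ_0(t)\,d\beta_T,
$$
where the error term does not depend on the metric.

3. Taking $U=c(K-2\pi\chi/V)$ covers the scalar operators considered in [FWW].

Theorem 1 has a logarithmic form which is valid even on the universal cover. Let $\tilde p_t$ be the heat kernel of the lift of $\Delta+U$ to this cover. Its restriction to the diagonal is a function on $M$.

**Theorem 1′.** *Let $M$ and $U$ be as in Theorem 1. The inequality*
$$
\frac1V\int_M\int_0^T\log\big(4\pi t\,\tilde p_t(x,x)\big)\,d\beta_T(t)\,dV(x)\ \ge\ \frac{\pi\chi T}{2V} \tag{1.5}
$$
*holds for all $T>0$ if $\chi\le0$, and for $T=V/\pi N$, $N=1,2,\dots$, if $M$ is the sphere. Moreover, if $\chi=0$ and $U=0$, then for each $T>0$,*
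$$
\frac1V\int_M\int_0^T4\pi t\,\tilde p_t(x,x)\,d\beta_T(t)\,dV(x)\ \ge\ 1, \tag{1.6}
$$
*with equality exactly when the metric is flat.*

These theorems come from two more general results. The first holds at each point and in every dimension. Let $p_t(x,y)$ be the kernel of $e^{-t\Delta}$ on a closed manifold, and define its entropy by
$$
H_x(t)=-\int_Mp_t(x,y)\log p_t(x,y)\,dV(y).
$$

**Theorem 2.** *On any closed, connected Riemannian manifold, for every point $x$ and every $T>0$,*
$$
\int_0^T\log p_t(x,x)\,d\beta_T(t)\ \ge\ -H_x(T/4). \tag{1.7}
$$

For the heat kernel of $\mathbb R^n$, both sides of (1.7) equal $-\frac n2\log(\pi eT)$. By contrast, the familiar consequence of Jensen's inequality, $\log p_{2t}(x,x)\ge-H_x(t)$, loses $\frac n2\log(e/2)$ on $\mathbb R^n$. Relations between entropy and return probabilities at large times have been studied on covering spaces and groups, see for example [Le1], [Le2], [PZ].

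The idea behind Theorem 2 is that a Euclidean Brownian loop of duration $t$ has, at time $s$, the distribution of a free Brownian particle at time $s(t-s)/t$. On a general manifold we use the heat flow, run with this clock, as a trial loop. Estimating a transition density by the cost of such a trial evolution is a standard device in the theory of Schrödinger bridges, see [F], [Leo]. Here the cost is linear in $H_x$, and $\beta_T$ inverts the resulting Abel transform.

The second result brings in the complex structure. Write $p^U_t$ for the kernel of $e^{-t(\Delta+U)}$.

**Theorem 3.** *Let $(M,\omega)$ be a closed, connected Kähler manifold of complex dimension $n$ and volume $V$, and let $U$ be smooth and real with mean zero. Let $f:M\to\mathbb{CP}^{N-1}$ be a holomorphic map whose image lies in no hyperplane, and set*
$$
d=\int_Mc_1\big(f^*\mathcal O(1)\big)\wedge\frac{\omega^{n-1}}{(n-1)!}.
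$$
*Then for every $T>0$,*
$$
\frac1V\int_M\int_0^T\log p^U_t(x,x)\,d\beta_T(t)\,dV(x)\ \ge\ \log\frac NV-\frac{\pi dT}V. \tag{1.8}
$$
*In particular, for any Kähler metric in a rational class on a complex torus,*
$$
\int_0^T\log\Big(\frac{(4\pi t)^n}{V}\operatorname{trace}e^{-t(\Delta+U)}\Big)\,d\beta_T(t)\ \ge\ 0. \tag{1.9}
$$

Holomorphic maps were used to bound $\lambda_1$ by Hersch [H], Yang-Yau [YY] and Bourguignon-Li-Yau [BLY]. We borrow the normalization of $f$ from [BLY]. The difference is that $N$ is matched to the time scale, and $f$ is used to bound an entropy rather than a Rayleigh quotient.

We close with some consequences for other spectral invariants.

**Corollary 4.** *Let $M$ be a closed, connected surface with any metric.*

*(a). Let $\phi\ge0$ be non-increasing on $(0,\infty)$, not identically zero, and tending to zero at infinity. Then $\int_0^\infty t^{3/2}\phi(t)R(t)\,dt>0$ whenever this integral converges absolutely.*

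*(b). For $\mu>0$ and $1<s\le5/2$,*
$$
\sum_{j\ge0}\frac1{(\lambda_j+\mu)^s}\ >\ \frac V{4\pi(s-1)\mu^{s-1}}+\frac\chi{6\mu^s}.
$$

*(c). For every $T>0$,*
$$
\operatorname{trace}\Delta^{-1}\ >\ \sum_{j\ge1}\frac{e^{-T\lambda_j}}{\lambda_j}+\frac V{4\pi}(\log 4T-\gamma)+\Big(\frac\chi6-1\Big)T,
$$
$$
-\log\det\Delta\ >\ \sum_{j\ge1}E_1(T\lambda_j)-\frac V{4\pi T}+\Big(\frac\chi6-1\Big)(\log T+\gamma).
$$

The right hand side of (b) consists of the first two terms of the expansion of the left hand side as $\mu\to\infty$. Both inequalities in (c) become equalities as $T\to0$.

## Section 2. Proofs of the Theorems.

We will use two moments of $\beta_T$, which follow from Euler's beta integral:
$$
\int t\,d\beta_T=\frac{3T}4,\qquad\qquad\int\log(4\pi t)\,d\beta_T=\log(\pi T)+1. \tag{2.1}
$$
For the second, note that $\int\log(t/T)\,d\beta_T=\psi(3/2)-\psi(2)=1-2\log2$, where $\psi=\Gamma'/\Gamma$.

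We will also use Jensen's inequality in the following form. If $q$ and $w$ are positive continuous functions with $\int_Mq\,dV=1$, then
$$
\log\int_Mw\,dV\ \ge\ \int_Mq\log\frac wq\,dV. \tag{2.2}
$$

Finally, the maximum principle gives
$$
e^{-t\|U\|_\infty}p_t\ \le\ p^U_t\ \le\ e^{t\|U\|_\infty}p_t. \tag{2.3}
$$
In particular $|\log p^U_t(x,x)|\le C(1+|\log t|)$ on $(0,T]\times M$, so the integrals in (1.7) and (1.8) converge absolutely.

**Proof of Theorem 2.** The derivative of the entropy is the Fisher information
$$
I_x(t)=H_x'(t)=\int_M\frac{|\nabla_yp_t(x,y)|^2}{p_t(x,y)}\,dV(y)\ \ge\ 0.
$$
The following estimate is needed only to justify limits. Its constant does not enter the results.

**Lemma 2.1.** *There exists $C=C(M,g)$ such that $I_x(t)\le C(1+1/t)$ for all $x\in M$ and $t>0$.*

It follows that $H_x(t)=O(|\log t|)$ as $t\to0$, uniformly in $x$.

For $t>0$ set
$$
\sigma(s)=\frac{s(t-s)}t,\qquad0\le s\le t/2,
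$$
and
$$
\Lambda_x(t)=H_x(t/4)+\frac12\int_0^{t/2}\big(1-\sigma'(s)\big)^2I_x(\sigma(s))\,ds. \tag{2.4}
$$
Since $1-\sigma'(s)=2s/t$ and $\sigma(s)\ge s/2$, the integrand is bounded.

**Proposition 2.2.** *For every smooth real function $U$, every $x\in M$ and every $t>0$,*
$$
\log p^U_t(x,x)\ \ge\ -\Lambda_x(t)-2\int_0^{t/2}\big(e^{-\sigma(s)\Delta}U\big)(x)\,ds. \tag{2.5}
$$

**Proposition 2.3.** *For every $x\in M$ and $T>0$,*
$$
\int_0^T\Lambda_x(t)\,d\beta_T(t)=H_x(T/4).
$$

Theorem 2 follows by integrating (2.5), with $U=0$, against $\beta_T$.

**Proof of Proposition 2.2.** Fix $x$ and $t$, and let $0<\varepsilon<t/2$. For $\varepsilon\le s\le t/2$ set
$$
\sigma_\varepsilon(s)=\sigma(s)+\varepsilon^2/t,\qquad q_s=p_{\sigma_\varepsilon(s)}(x,\cdot),\qquad u_s=p^U_s(x,\cdot).
$$
The functions $q$ and $u$ are smooth and positive on $[\varepsilon,t/2]\times M$. They satisfy
$$
\int_Mq_s\,dV=1,\qquad\partial_sq=-\sigma'\Delta q,\qquad\partial_su=-\Delta u-Uu.
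$$
Consider the relative entropy
$$
D(s)=\int_Mq_s\log\frac{q_s}{u_s}\,dV.
$$
Since $\sigma_\varepsilon(\varepsilon)=\varepsilon$, we get $D(\varepsilon)\le\varepsilon\|U\|_\infty$ from (2.3).

Write $a=\nabla\log q$ and $b=\nabla\log u$. Differentiating $D$ and integrating by parts gives
$$
\begin{aligned}
D'(s)&=-\sigma'\int_M(\Delta q)\log\frac qu\,dV+\int_M\frac qu\,\Delta u\,dV+\int_MqU\,dV\\
&=-\sigma'\int_Mq\,\langle a,a-b\rangle\,dV+\int_Mq\,\langle b,a-b\rangle\,dV+\int_MqU\,dV\\
&=\int_Mq\,\Big((1-\sigma')\langle a,a-b\rangle-|a-b|^2\Big)\,dV+\int_MqU\,dV.
\end{aligned}
$$
Completing the square in $a-b$, we obtain
$$
D'(s)\ \le\ \frac{(1-\sigma'(s))^2}4\,I_x(\sigma_\varepsilon(s))+\big(e^{-\sigma_\varepsilon(s)\Delta}U\big)(x). \tag{2.6}
$$

The kernel $p^U$ is symmetric, so $p^U_t(x,x)=\int_Mu_{t/2}^2\,dV$. Applying (2.2) with $w=u_{t/2}^2$ and $q=q_{t/2}$ gives
$$
\log p^U_t(x,x)\ \ge\ \int_Mq_{t/2}\log\frac{u_{t/2}^2}{q_{t/2}}\,dV=-2D(t/2)-H_x\Big(\frac t4+\frac{\varepsilon^2}t\Big).
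$$
Now estimate $D(t/2)$ by integrating (2.6) over $[\varepsilon,t/2]$, and let $\varepsilon\to0$. By Lemma 2.1 and the inequality $\sigma_\varepsilon(s)\ge s/2$, the right hand side of (2.6) is bounded uniformly in $s$ and $\varepsilon$. Dominated convergence gives (2.5). ∎

**Proof of Proposition 2.3.** Set $h(\tau)=H_x(\tau/4)$, so that $h'(\tau)=\frac14I_x(\tau/4)\ge0$. In (2.4) substitute $\tau=4\sigma(s)$. Then
$$
y:=\sigma'(s)=\sqrt{1-\tau/t},\qquad\qquad ds=\frac{d\tau}{4y},
$$
and hence
$$
\Lambda_x(t)=h(t)+\int_0^tk(\tau,t)\,h'(\tau)\,d\tau,\qquad k(\tau,t)=\frac{(1-y)^2}{2y}=\frac{2t-\tau}{2\sqrt{t(t-\tau)}}-1. \tag{2.7}
$$

The measure $dt/\big(\pi\sqrt{(t-\tau)(T-t)}\big)$ on $(\tau,T)$ has mass $1$ and mean $(\tau+T)/2$. Therefore
$$
\int_\tau^T\big(k(\tau,t)+1\big)\,d\beta_T(t)=\frac1{\pi T}\int_\tau^T\frac{2t-\tau}{\sqrt{(t-\tau)(T-t)}}\,dt=1.
$$
As $\beta_T$ is a probability measure, this says that
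$$
\int_\tau^Tk(\tau,t)\,d\beta_T(t)=\beta_T\big((0,\tau)\big).
$$
Both $k$ and $h'$ are non-negative, so we may interchange the order of integration twice to get
$$
\int_0^T\!\!\int_0^tk(\tau,t)h'(\tau)\,d\tau\,d\beta_T(t)=\int_0^Th'(\tau)\,\beta_T\big((0,\tau)\big)\,d\tau=\int_0^T\big(h(T)-h(t)\big)\,d\beta_T(t).
$$
The function $h$ is integrable against $\beta_T$ by Lemma 2.1. Adding $\int h\,d\beta_T$ and using (2.7), we find $\int\Lambda_x\,d\beta_T=h(T)$. ∎

**Proof of Theorem 3.** The heat semigroup preserves integrals. Hence the last term of (2.5) has mean zero in $x$ when $U$ does. Propositions 2.2 and 2.3 then give
$$
\frac1V\int_M\int_0^T\log p^U_t(x,x)\,d\beta_T\,dV\ \ge\ -\frac1V\int_MH_x(T/4)\,dV. \tag{2.8}
$$
So (1.8) will follow once we show that for all $\sigma>0$,
$$
\frac1V\int_MH_x(\sigma)\,dV\ \le\ \log\frac VN+\frac{4\pi d\sigma}V. \tag{2.9}
$$

We use the letter $f$ also for a local holomorphic lift of $f$ to $\mathbb C^N\setminus\{0\}$. For a unit vector $v\in\mathbb C^N$, the functions
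$$
w_v=\frac{|\langle f,v\rangle|^2}{|f|^2},\qquad\qquad\theta=-\Delta\log|f|^2
$$
do not depend on the lift and are smooth on $M$. We need two lemmas, which are proved in Section 3.

**Lemma 2.4.** *We have $\theta\ge0$ and $\int_M\theta\,dV=4\pi d$. For every unit vector $v$ and every $\varepsilon>0$,*
$$
\Delta\log(w_v+\varepsilon)\ \le\ \theta.
$$

**Lemma 2.5** (Bourguignon-Li-Yau [BLY]). *After composing $f$ with a suitable element of $SL(N,\mathbb C)$, we have $\int_Mw_v\,dV=V/N$ for every unit vector $v$.*

Normalize $f$ as in Lemma 2.5. This does not change $d$. Fix $x\in M$ and take $v=f(x)/|f(x)|$, so that $w_v(x)=1$. By Lemma 2.4,
$$
\frac{\partial}{\partial s}\,e^{-s\Delta}\log(w_v+\varepsilon)\ \ge\ -e^{-s\Delta}\theta.
$$
Evaluating at $x$ and integrating in $s$ gives
$$
\int_Mp_\sigma(x,\cdot)\log(w_v+\varepsilon)\,dV\ \ge\ -\int_0^\sigma\big(e^{-s\Delta}\theta\big)(x)\,ds.
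$$
On the other hand, (2.2) with $q=p_\sigma(x,\cdot)$ and $w=w_v+\varepsilon$ gives
$$
\log\Big(\frac VN+\varepsilon V\Big)\ \ge\ \int_Mp_\sigma(x,\cdot)\log(w_v+\varepsilon)\,dV+H_x(\sigma).
$$
Combining these and letting $\varepsilon\to0$, we obtain
$$
H_x(\sigma)\ \le\ \log\frac VN+\int_0^\sigma\big(e^{-s\Delta}\theta\big)(x)\,ds.
$$
The function $\theta$ does not depend on $x$, and $\int_Me^{-s\Delta}\theta\,dV=4\pi d$. Averaging over $x$ proves (2.9), and hence (1.8).

To prove (1.9), write $M=\mathbb C^n/L$ and let $r>0$ be rational. Lift $\omega$ and $U$ to the cover $M'=\mathbb C^n/lL$, of volume $V'$. If the integer $l$ is sufficiently divisible, then $r[\omega]$ is the first Chern class of the square of an ample line bundle on $M'$. Such a square has no base points, and its space of sections has dimension $\int_{M'}(r\omega)^n/n!$, see [GH, Chapter 2, Section 6].

Thus (1.8) applies on $M'$ with $N=r^nV'$ and $d=nrV'$, and its right hand side equals $n(\log r-\pi rT)$. The heat kernel of $M$ is the sum of the translates of the heat kernel of $M'$, so the same lower bound holds for the left hand side of (1.8) on $M$. Letting $r\to1/\pi T$, this bound tends to $-n(\log(\pi T)+1)$. Now (1.9) follows from (2.1) and Jensen's inequality in $x$. ∎

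**Proof of Theorem 1′.** Suppose first that $M$ is orientable. It is then a Kähler curve of genus $1-\chi/2$. Let $N\ge1$ be an integer. By Riemann's inequality, a line bundle of degree $N-\chi/2$ has at least $N$ independent holomorphic sections. After their common zeros are removed, $N$ such sections define a map to $\mathbb{CP}^{N-1}$ whose image lies in no hyperplane, with $d\le N-\chi/2$. From (1.8) and (2.1),
$$
\frac1V\int_M\int_0^T\log\big(4\pi t\,p^U_t(x,x)\big)\,d\beta_T\,dV\ \ge\ \Big(\log\frac{\pi TN}V+1-\frac{\pi TN}V\Big)+\frac{\pi\chi T}{2V}. \tag{2.10}
$$
The bracket vanishes when $T=V/\pi N$. This proves (1.5) for the sphere.

Now let $\chi\le0$, with $M$ orientable or not. The fundamental group of $M$ is infinite and residually finite. Hence it has a decreasing sequence of normal subgroups $\Gamma_i$ of finite index with trivial intersection, and we may suppose that the corresponding covers $M_i$ are orientable. Their areas $V_i$ tend to infinity, and $\chi(M_i)/V_i=\chi/V$.

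The diagonal of the heat kernel of $\Delta+U$ on $M_i$ is the function on $M$ given by
$$
p^{(i)}_t(x)=\sum_{\alpha\in\Gamma_i}\tilde p_t(\tilde x,\alpha\tilde x),
$$
where $\tilde x$ is any lift of $x$. It is at most $p^U_t(x,x)$, and it decreases to $\tilde p_t(x,x)$ as $i\to\infty$.

Apply (2.10) on $M_i$ with $N=\lceil V_i/\pi T\rceil$. The bracket tends to zero. The left hand side tends to that of (1.5) by monotone convergence. This proves (1.5).

If $\chi=0$ and $U=0$, then (1.6) follows from (1.5) and the inequality $z-1\ge\log z$. Equality forces $4\pi t\,\tilde p_t(x,x)=1$ on $(0,T)\times M$. Since
$$
4\pi t\,\tilde p_t(x,x)=1+\tfrac13K(x)t+O(t^2),
$$
this gives $K=0$. Conversely, if $K=0$ then the universal cover is the Euclidean plane and equality holds. ∎

**Proof of Theorem 1.** By (2.1), the inequality (1.4) is equivalent to
$$
\frac1V\int_M\int_0^T4\pi t\,p^U_t(x,x)\,d\beta_T\,dV\ >\ 1+\frac{\pi\chi T}{2V}. \tag{2.11}
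$$

If $\chi\le0$, then $p^U_t(x,x)>\tilde p_t(x,x)$. So (2.11) follows from (1.5) and the inequality $z\ge1+\log z$.

If $M$ is the sphere, set
$$
r=\frac{\pi T}V,\qquad N=\lfloor1/r\rfloor+1,\qquad\xi=(N-1)r.
$$
Then $1-r<\xi\le1$, and the right hand side of (2.10) equals $\log(\xi+r)+1-\xi$. By Jensen's inequality, the left hand side of (2.11) is at least
$$
(\xi+r)e^{1-\xi}.
$$
This is a decreasing function of $\xi$ for $\xi\ge1-r$. It is therefore at least its value $1+r$ at $\xi=1$, which is the right hand side of (2.11).

Equality in Jensen's inequality would make $tZ(t)$ constant on $(0,T)$, and hence on $(0,\infty)$ by analyticity. But $U$ has mean zero, so testing with the constant function shows that the lowest eigenvalue of $\Delta+U$ is at most zero. Thus $Z(t)\ge1$ for all $t$, and the inequality is strict.

The remaining case is the projective plane. Its heat trace is at least half the heat trace of its double cover, while its area and Euler characteristic are exactly half those of the cover. So (1.4) follows from the case of the sphere. ∎

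**Proof of Corollary 4.** Write (1.4) with $S$ in place of $T$, multiply by $(T-S)^{-1/2}$, and integrate over $0<S<T$. Since
$$
\int_t^T\frac{dS}{\sqrt{(S-t)(T-S)}}=\pi,
$$
we obtain
$$
\int_0^Tt^{3/2}R(t)\,dt>0\qquad\text{for all }T>0. \tag{2.12}
$$

For (a), write $\phi=\int_0^\infty1_{\{\phi>c\}}\,dc$. For $c>0$ the set $\{\phi>c\}$ is either empty or a bounded interval with left endpoint $0$, and it is non-empty for small $c$. So (a) follows from (2.12) and Fubini's theorem.

For (b), the difference of the two sides equals
$$
\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-\mu t}R(t)\,dt.
$$
Apply (a) with $\phi(t)=t^{s-5/2}e^{-\mu t}$.

For (c), apply (a) with $\phi=t^{-3/2}1_{(0,T)}$ and with $\phi=t^{-5/2}1_{(0,T)}$, and use (1.2) and (1.3). All these integrals converge absolutely, because $R$ is bounded and is $O(t)$ at zero. ∎

## Section 3. Proofs of the auxiliary results.

**Proof of Lemma 2.1.** The Ricci curvature of a closed manifold is bounded below. The gradient estimate of Li and Yau [LY] therefore gives a constant $C=C(M,g)$ such that every positive solution $p$ of the heat equation on $(0,\infty)\times M$ satisfies
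$$
\frac{|\nabla p|^2}{p^2}-2\,\frac{\partial_tp}p\ \le\ C\Big(1+\frac1t\Big).
$$
Take $p=p_t(x,\cdot)$, multiply by $p$, and integrate over $M$. The term containing $\partial_tp$ integrates to zero. ∎

**Proof of Lemma 2.4.** On a Kähler manifold, every smooth real function $u$ satisfies
$$
\frac i{2\pi}\partial\bar\partial u\wedge\frac{\omega^{n-1}}{(n-1)!}=-\frac1{4\pi}\,\Delta u\ dV. \tag{3.1}
$$
In particular $\Delta u\le0$ when $u$ is plurisubharmonic.

The form $\frac i{2\pi}\partial\bar\partial\log|f|^2$ is non-negative and represents $c_1(f^*\mathcal O(1))$. By (3.1), this gives $\theta\ge0$ and $\int_M\theta\,dV=4\pi d$.

Locally we have
$$
\log(w_v+\varepsilon)=\log\big(|\langle f,v\rangle|^2+\varepsilon|f|^2\big)-\log|f|^2.
$$
The first term on the right is the logarithm of the squared norm of the nowhere vanishing holomorphic vector $(\langle f,v\rangle,\sqrt\varepsilon\,f)$. It is therefore smooth and plurisubharmonic. Applying $\Delta$ gives the stated inequality. ∎

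**Proof of Lemma 2.5.** We include a proof for completeness. First we show that there exists $C$ with
$$
\int_M\log w_v\,dV\ \ge\ -C\qquad\text{for all unit vectors }v. \tag{3.2}
$$
The function $v\mapsto\max_Mw_v$ is continuous on the unit sphere. It is positive because the image of $f$ lies in no hyperplane. Hence it is bounded below by some $c>0$.

Choose a constant $c_0$ such that the Green's function satisfies $G+c_0\ge0$, and set $u=\log(w_v+\varepsilon)$. By Lemma 2.4, for every $x\in M$,
$$
u(x)-\frac1V\int_Mu\,dV=\int_M\big(G(x,\cdot)+c_0\big)\Delta u\,dV\ \le\ c_0V\|\theta\|_\infty.
$$
Take $x$ to be a point where $w_v\ge c$, and let $\varepsilon\to0$. This gives (3.2).

For positive definite Hermitian matrices $B$ of determinant $1$, define
$$
\Phi(B)=\int_M\log\frac{\langle Bf,f\rangle}{|f|^2}\,dV.
$$
Applying (3.2) to a unit eigenvector for the largest eigenvalue of $B$ gives
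$$
\Phi(B)\ \ge\ V\log\|B\|-C.
$$
Thus $\Phi$ is continuous with compact sublevel sets, and it attains its minimum at some $B_0$.

Replacing $f$ by $B_0^{1/2}f$, we may suppose that the minimum is attained at the identity. Differentiating along $B=e^{\tau X}$ shows that
$$
\int_M\frac{\langle Xf,f\rangle}{|f|^2}\,dV=0
$$
for every Hermitian matrix $X$ of trace zero. Taking $X=vv^*-I/N$ gives $\int_Mw_v\,dV=V/N$. ∎

**Proof of (1.2) and (1.3).** The Green's function is given by
$$
G(x,y)=\int_0^\infty\Big(p_t(x,y)-\frac1V\Big)\,dt.
$$
Write $\rho=d(x,y)$. The heat parametrix on a surface shows that $p_t(x,y)-(4\pi t)^{-1}e^{-\rho^2/4t}$ is bounded for $0<t\le T$. Moreover, as $\rho\to0$,
$$
\int_0^T\frac{e^{-\rho^2/4t}}{4\pi t}\,dt=\frac1{4\pi}E_1\Big(\frac{\rho^2}{4T}\Big)=-\frac{\log\rho}{2\pi}+\frac{\log4T-\gamma}{4\pi}+o(1).
$$
Letting $y\to x$ and using dominated convergence, we get
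$$
m(x)=\frac{\log4T-\gamma}{4\pi}+\int_0^T\Big(p_t(x,x)-\frac1{4\pi t}-\frac1V\Big)\,dt+\int_T^\infty\Big(p_t(x,x)-\frac1V\Big)\,dt.
$$
Integrating over $M$ gives (1.2).

The continuation of $\zeta(s)=\sum_{j\ge1}\lambda_j^{-s}$ to $\Re s>-1$ is given by
$$
\Gamma(s)\zeta(s)=\int_0^Tt^{s-1}R\,dt+\frac{VT^{s-1}}{4\pi(s-1)}+\Big(\frac\chi6-1\Big)\frac{T^s}s+\int_T^\infty t^{s-1}\big(Z(t)-1\big)\,dt.
$$
Since $1/\Gamma(s)=s+\gamma s^2+O(s^3)$ and $-\log\det\Delta=\zeta'(0)$, this gives (1.3). ∎
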